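\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand\ind{\operatorname{ind}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\ch{\operatorname{ch}}
\newcommand\Ch{\operatorname{Ch}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Op{\operatorname{Op}}
\newcommand\End{\operatorname{End}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\A{\mathcal A}
\newcommand\D{\mathcal D}
\newcommand\G{\mathcal G}
\newcommand\J{\mathcal J}
\newcommand\N{\mathcal N}
\newcommand\R{\mathcal R}
\newcommand\T{\mathcal T}
\newcommand\V{\mathcal V}
\newcommand\W{\mathcal W}
\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\an{\phi^{\rm an}}
\newcommand\topo{\phi^{\rm top}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
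\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Index of a sum of Fourier integral operators]
{Local formula for the index of a sum of Fourier integral operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed manifold and $\Gamma$ any discrete group acting on $S^*X$ by contact diffeomorphisms. We compute the index of a finite sum of Fourier integral operators associated with elements of $\Gamma$, when its symbol is invertible in the algebraic crossed product. The index is a sum of integrals of explicit differential forms over the fixed point sets of the elements of finite order. No invariant metric, growth condition or transversality is assumed. The proof compares two cyclic cocycles on flat families of Bott elements, and uses the $\ell^1$-Bass theorem to discard the elements of infinite order.

A sum with one term is the subject of the index theorems of Epstein--Melrose and Leichtnam--Nest--Tsygan. For isometric actions our formula extends to symbols invertible in the $\ell^1$ crossed product. It fails for symbols invertible only in the maximal $C^*$ crossed product.
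\end{abstract}

\maketitle \tableofcontents

\section{Introduction}

Let $X$ be a smooth closed manifold of dimension $n$, and let $\Gamma$ be a discrete group acting on $N=S^*X$ by contact diffeomorphisms which preserve the coorientation. Put $H=L^2(X,\Omega_{1/2})$. We consider finite sums
$$
D=\sum_{\gamma\in\Gamma}D_\gamma:\ H^q\longrightarrow H^q ,
$$
where $D_\gamma$ is a matrix of Fourier integral operators of order zero associated with $\gamma$. The principal symbols of the terms make up a matrix $\sigma(D)$ over an algebra $\A$, the algebraic crossed product $C^\infty(N)\rtimes\Gamma$ twisted by the Maslov bundles. As in \cite{S-S1}, $D$ is called \emph{elliptic} if $\sigma(D)$ is invertible over $\A$. The individual terms need not be elliptic.

For a sum with one term, computing $\ind D$ is the Atiyah--Weinstein problem \cite{W}. It was solved by Epstein and Melrose \cite{E-M} and, for operators between two different manifolds, by Leichtnam, Nest and Tsygan \cite{L-N-T}. Later work extends this to Stein fillings \cite{E,B-L-T-W} and to families \cite{D-G-M-R}.

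With several terms, one can no longer glue two ball bundles as in \cite{L-N-T}. When $\Gamma$ acts by diffeomorphisms of $X$, there are index formulas for isometric actions of groups of polynomial growth \cite{N-S-S} and for the powers of one diffeomorphism \cite{S-St}. For any group of diffeomorphisms, Perrot and Rodsphon \cite{P-R} computed the contribution of the identity, and Perrot \cite{P} gave residue formulas at suitable fixed point sets. The problem for contact transformations comes from Savin, Schrohe and Sternin \cite{S-S-S}. Savin and Schrohe \cite{S-S1} reduced it, for a class of groups containing the virtually abelian ones, to algebraic indices localized at the elements of finite order, and left these to be computed. The algebraic index at the identity is treated by Gorokhovsky, de Kleijn and Nest \cite{G-K-N}. Isometric linear canonical transformations of $T^*\RR^n$ are treated in \cite{S-S2}.

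Here we compute all the contributions, for every group and every action.

\medskip

The formula uses the following notation, made precise in Section 2. The Maslov bundles are flat, so elements of $\A$ can be differentiated. For an invertible matrix $u$ over $\A$ put
\begin{equation}\label{ch}
\ch(u)=-\sum_{k\ge1}\frac{(k-1)!}{(2\pi i)^k(2k-1)!}\,\tr\,(u^{-1}du)^{2k-1}.
\end{equation}
If $g$ has finite order, its fixed point set $N^g$ is a contact manifold, and the character of the metaplectic representation trivializes the Maslov bundle of $g$ over it. The coefficient of $g$ in $\ch(u)$ then restricts to a differential form $\ch_g(u)$ on $N^g$. The derivatives of the elements of $\Gamma$ act on every tensor bundle $V$ of $N$, which gives a twisted symbol $u\otimes V$. Finally, $\hat A_r$ is an explicit linear combination of tensor bundles, depending only on $n$ and $r$. Its Chern character is the $\hat A$-class of the Lefschetz formula for elements of order $r$.

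\medskip

The strategy is the following. The contribution of a conjugacy class to the index is the pairing of $\sigma(D)$ with a cyclic cocycle. For an element $g$ of finite order, such a cocycle is the same thing as a class in the cohomology of $N^g$, equivariant under the centralizer of $g$. This class is determined by its pull-backs along sections of flat bundles with fibre $N^g$. Each pull-back is read off from the index of a family of operators concentrated near the section, and this family is asymptotically a harmonic oscillator.

\medskip

The paper proceeds as follows.

\medskip

\noindent{\bf 1.} Section 2 describes the algebra $\A$ and the ingredients of the formula.

\medskip

\noindent{\bf 2.} Section 3 splits the index into localized indices, one for each conjugacy class, and shows that those of infinite order vanish.

\medskip

\noindent{\bf 3.} Section 4 converts cyclic cocycles into equivariant cohomology classes, and Section 5 computes the index of the test families.

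\medskip

\noindent{\bf 4.} Section 6 proves the main result (Theorem \ref{main}).

\medskip

{\em For every group $\Gamma$ and every elliptic $D$,
$$
\ind D=\sum_{g\ \text{\rm of finite order}}\ \int_{N^g}\ch_g\big(\sigma(D)\otimes\hat A_{r(g)}\big),
$$
where $r(g)$ is the order of $g$. The sum is finite, and the terms of each conjugacy class add up to its localized index.}

\medskip

\noindent{\bf 5.} Section 7 asks how far ellipticity can be weakened (Theorems \ref{isom} and \ref{kazhdan}).

\medskip

{\em If $\Gamma$ preserves a metric on $N$, the formula holds whenever $\sigma(D)$ is invertible in the $\ell^1$ completion of $\A$, whatever the growth of $\Gamma$. For symbols invertible in the maximal $C^*$-completion, the index is in general not the sum of the contributions of the elements of finite order.}

\begin{remark}
The vanishing at elements of infinite order rests on the $\ell^1$-Bass theorem of the recent preprint \cite{O}, which for amenable groups was known earlier \cite{B-C-M}. The computation at elements of finite order does not use it.

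Several devices below are borrowed. Twisting by tensor bundles to produce characteristic classes comes from Connes \cite{C2}. The description of localized cyclic cohomology follows Brylinski and Nistor \cite{B-N}. Identifying an index cocycle by testing it on geometric cycles is in the spirit of \cite{C-M}. Section 5 uses the classical harmonic approximation \cite{Si}, and its conclusion is close to the equivariant family theorem for Szeg\H o projections of \cite{D-G-M-R}.
\end{remark}

\begin{remark}
Two questions are not settled here. For non-isometric actions and symbols invertible only in the $\ell^1$ completion, we prove that the index localizes at the elements of finite order, but we have no formula for the terms. We also do not decide whether a single contact transformation of a cosphere bundle can have nonzero contact degree (see \cite{D-G-M-R}).
\end{remark}

\section{Symbolic calculus for sums of Fourier integral operators}

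\subsection{The algebra of symbols}

Each $\gamma\in\Gamma$ acts on $T_0^*X=T^*X\setminus X$ as a homogeneous symplectomorphism. Let $I^m(\gamma)$ be the Fr\'echet space of classical Fourier integral operators of order $m$ associated with its graph. We use the following facts from \cite[Chapter XXV]{H}. One has $I^m(\gamma)I^{m'}(\gamma')\subset I^{m+m'}(\gamma\gamma')$ and $I^m(\gamma)^*=I^m(\gamma^{-1})$. The principal symbol identifies $I^0(\gamma)/I^{-1}(\gamma)$ with $C^\infty(N,L_\gamma)$. Here $L_\gamma$ is the Maslov bundle, a flat Hermitian line bundle which is trivial as a smooth bundle. The essential norm of an element of $I^0(\gamma)$ is the supremum norm of its symbol, and the elements of $I^{-n-1}(\gamma)$ are of trace class.

We need the metaplectic description of the symbol. For $z=(z_0,\xi)\in T_0^*X$ and a Schwartz function $f$, define in local coordinates the wave packet
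$$
W_h^zf=h^{-n/4}e^{i\xi\cdot(\,\cdot\,-z_0)/h}f\big(h^{-1/2}(\,\cdot\,-z_0)\big),
$$
cut off near $z_0$. Let $A\in I^0(\gamma)$. Expanding the phase of $A$ to second order gives
\begin{equation}\label{packet}
AW_h^zf=W_h^{\gamma z}\big(\sigma(A)(z)f\big)+O(h^{1/2})
\end{equation}
in $L^2$, locally uniformly in $z$, where $\sigma(A)(z)$ is a scalar multiple of a metaplectic operator lying over $d\gamma_z$; see \cite{G-U-W}. Applied to changes of coordinates, \eqref{packet} makes the profiles $f$ into a bundle with fibres $\mathcal S_z$. The fibre $L_\gamma(z)$ is the line of operators $\mathcal S_z\to\mathcal S_{\gamma z}$ spanned by the metaplectic operators over $d\gamma_z$. Its flat sections are locally the constant multiples of metaplectic operators, and symbols multiply by composition.

Define the $\Gamma$-graded algebras
$$
\D=\bigoplus_\gamma I^0(\gamma),\qquad \J=\bigoplus_\gamma I^{-n-1}(\gamma),\qquad \T=\D/\J ,
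$$
and $\A=\bigoplus_\gamma C^\infty(N,L_\gamma)$. The maps $\D\to\T\to\A$ have continuous linear sections preserving the grading, and the kernel of $\T\to\A$ is nilpotent. Composition preserves flat sections, so $\bigoplus_\gamma\Omega^\bullet(N,L_\gamma)$ is a differential graded algebra. The form \eqref{ch} lies in it.

\subsection{Fixed points}

A compatible complex structure $J$ on $T_z(T_0^*X)$ determines a line $\mathbb V\subset\mathcal S_z$ of Gaussians and an $n$-dimensional space $E$ of creation operators. The space $\mathbb V\otimes\Sym E$ is dense in $\mathcal S_z$, and $E\oplus\overline E=T_z(T_0^*X)\otimes\CC$. A metaplectic operator over a unitary map $U$ acts on $\mathbb V$ by a square root of $\det(U|_E)$.

Let $g$ have finite order. The components of $N^g$ are closed contact submanifolds. We orient a component of dimension $2k-1$ by $\vartheta\wedge(d\vartheta)^{k-1}$, where $\vartheta$ is the restriction of the Liouville form. At a fixed point $z$ choose a $g$-invariant $J$, and write $E=E_1\oplus E'$, where $E_1$ is the fixed subspace and $E'$ is the sum of the other eigenspaces. An element $\ell\in L_g(z)$ acts on $\mathbb V$ by a scalar $\epsilon(\ell)$. Put
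$$
\Theta_g(\ell)=\frac{\epsilon(\ell)}{\det(1-g|_{E'})}.
$$
The invariant structures $J$ form a connected set, the eigenvalues of $g|_E$ are locally constant, and $\epsilon(\ell)^2=\det(g|_E)$ for metaplectic $\ell$. Hence $\Theta_g$ does not depend on $J$ and is a flat trivialization of $L_g|_{N^g}$. It is invariant under conjugation, so $\Theta_{\gamma\gamma'}(\ell\ell')=\Theta_{\gamma'\gamma}(\ell'\ell)$ whenever both sides are defined. We set
$$
\ch_g(u)=\Theta_g\big(\ch(u)_g|_{N^g}\big),
$$
where $\ch(u)_g$ is the coefficient of $g$.

\subsection{Twisting by tensor bundles}

Let $V$ be a tensor product of exterior powers of $TN\otimes\CC$, and write it as a summand of a trivial bundle $N\times\CC^l$. Each $\gamma$ acts on $V$ by a map $V(d\gamma)$, which we extend by zero on the complement. Then $a_\gamma\mapsto a_\gamma\otimes V(d\gamma)$ defines a non-unital homomorphism $\iota_V:\A\to M_l(\A)$. For invertible $u$ put $u\otimes V=\iota_V(u)+1-\iota_V(1)$.

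For a root of unity $\lambda$, let $f_\lambda$ be the holomorphic germ at $\lambda$ given by
$$
f_1(\zeta)=\Big(\frac{\log\zeta}{\zeta^{1/2}-\zeta^{-1/2}}\Big)^{1/2},\qquad
f_\lambda(\zeta)=\Big(\frac{1-\lambda}{1-\zeta}\Big)^{1/2}\quad(\lambda\ne1),
$$
with $f_\lambda(\lambda)=1$.

\begin{definition}
Let $p_r$ be the polynomial of least degree which agrees with $f_\lambda$ modulo $(\zeta-\lambda)^{2n}$ for every $\lambda$ with $\lambda^r=1$. Factoring $p_r$, write the function $\det p_r(\,\cdot\,)$ on $GL_{2n-1}$ as a linear combination $\sum_Vc_V\chi_V$ of characters of tensor products of exterior powers. We put $\hat A_r=\sum_Vc_VV$ and
$$
\ch_g(u\otimes\hat A_r)=\sum_Vc_V\ch_g(u\otimes V).
$$
\end{definition}

\section{Regularized index formula and localization}

Call $D\in M_q(\D)$ \emph{$\ell^1$-elliptic} if $\sigma(D)$ is invertible in the completion of $M_q(\A)$ for the norm $\|a\|_1=\sum_\gamma\sup|a_\gamma|$. Elliptic operators are $\ell^1$-elliptic.

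Let $\mathcal L$ be the convolution algebra of summable families, indexed by $\Gamma$, of bounded operators on $H^q$. Let $\mathcal I$ be the ideal of families summable in trace norm. Write $[g]$ for the conjugacy class of $g$, and put
$$
\tau_g(T)=\sum_{\gamma\in[g]}\Tr T_\gamma,\qquad T\in\mathcal I .
$$
This functional vanishes on $[\mathcal L,\mathcal I]$.

The $\ell^1$-Bass theorem \cite[Theorem 1.1]{O} states the following. \emph{For every discrete group $\Gamma$ and every idempotent matrix $p$ over $\ell^1(\Gamma)$, the number $\sum_{\gamma\in[g]}\tr p(\gamma)$ is zero for all conjugacy classes except finitely many, which consist of elements of finite order.}

\begin{proposition}\label{loc}
Let $D$ be $\ell^1$-elliptic.

1) $D$ has an inverse $R\in\mathcal L$ modulo $\mathcal I$. The localized indices $\ind_gD=\tau_g([D,R])$ do not depend on $R$. The operator $D$ is Fredholm, and $\ind D=\sum_{[g]}\ind_gD$.

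2) $\ind_gD=0$ except for finitely many classes of elements of finite order.
\end{proposition}

\begin{proof}
1) Choose $R_0\in M_q(\D)$ with $\|1-\sigma(R_0D)\|_1<1$. Then $1-R_0D=S+T$, where $S$ has norm less than one in $\mathcal L$ and $T$ is a finite family of operators of finite rank. So $(1-S)^{-1}R_0$ is a left inverse modulo $\mathcal I$, and a right inverse is found in the same way. Two inverses differ by an element of $\mathcal I$. Summation over $\Gamma$ is a homomorphism sending $\mathcal I$ to trace class operators, so the last assertion is the usual formula $\ind D=\Tr[D,R]$.

2) The index of $D$ in $K_0(\mathcal I)$ is $[P]-[P_0]$, where $P_0$ is a scalar idempotent matrix and $P-P_0$ has entries in $\mathcal I$. One has $\ind_gD=\tau_g(P-P_0)$. For a large enough projection $\pi$ of finite rank on $H^q$, the element $P_0+\pi(P-P_0)\pi$ is close to $P$. Holomorphic functional calculus turns it into an idempotent $P'$ similar to $P$, with $P'-P_0=\pi(P'-P_0)\pi$. Thus $\ind_gD=\tau_g(\pi P')-\tau_g(\pi P_0)$, and $\pi P'$, $\pi P_0$ are idempotent matrices over $\ell^1(\Gamma)$. Apply the $\ell^1$-Bass theorem.
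\end{proof}

\section{Cyclic cocycles and flat families}

In this section and the next, $g$ is an element with $g^r=e$. We denote by $C$ the group it generates and by $Z$ its centralizer.

\subsection{Two cocycles}

We use the periodic $(b,B)$ complex $CC(\R)=\prod_m\R^+\otimes\R^{\otimes m}$ of an algebra $\R$, with a unit adjoined in the first factor when $m>0$. It is functorial for non-unital homomorphisms. Cochains on $\A$ and $\T$ are continuous and have finitely many nonzero components. The Chern character of an invertible matrix is
$$
\Ch(u)=\sum_{k\ge1}(-1)^k(k-1)!\,\tr\,(u^{-1}\otimes u)^{\otimes k}.
$$
Traces of matrices are understood from now on. We use twice the following consequence of the Cartan homotopy formula for the Euler derivation \cite{Go}.

\medskip

\noindent$(*)$ If $\R$ is graded by nonnegative weights, each part of $CC(\R)$ of positive weight is contractible. The homotopy is an explicit finite formula in each degree.

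\medskip

Extend $\tau_g$ from $\J$ to a continuous linear form $\tilde\tau_g$ on $\D$ supported on $[g]$. Then $\psi_g(A,A')=\tilde\tau_g([A,A'])$ vanishes if $A$ or $A'$ lies in $\J$. It is therefore a cyclic cocycle on $\T$, and $\langle\psi_g,\Ch(D)\rangle=\ind_gD$ for elliptic $D$.

Filter $\T$ by the order. By $(*)$, the cochains on $\T$ modulo those coming from $\A$ have an exhaustive increasing filtration with acyclic quotients. The homotopies preserve continuity and the conjugacy class of the total degree. Hence $\psi_g$ is cohomologous to the pull-back of an odd cocycle $\an$ on $\A$ supported on $[g]$, and
\begin{equation}\label{anpair}
\langle\an,\Ch(\sigma(D))\rangle=\ind_gD .
\end{equation}

Next let $\phi^0$ have the components
$$
\phi^0(a_0,\dots,a_{2k-1})=\frac{(2\pi i)^{-k}}{(2k-1)!}\sum_{\gamma\in[g]}\int_{N^\gamma}\Theta_\gamma\big((a_0\,da_1\cdots da_{2k-1})_\gamma\big).
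$$
Each of them is the character of a closed graded trace, hence a cyclic cocycle. Put $\topo=\sum_Vc_V\,\iota_V^*\phi^0$, with the coefficients of $\hat A_r$. Then
\begin{equation}\label{toppair}
\langle\topo,\Ch(u)\rangle=\sum_{\gamma\in[g]}\int_{N^\gamma}\ch_\gamma(u\otimes\hat A_r).
\end{equation}
We shall prove that $\an$ and $\topo$ are cohomologous.

\subsection{Reduction to differential forms}

For $\R=\A$, $\T$ or $\D$, consider the completed tensor products
$$
\bigoplus_{x_0,\dots,x_m\in\Gamma}\R_{x_0^{-1}x_1}\otimes\R_{x_1^{-1}x_2}\otimes\cdots\otimes\R_{x_m^{-1}gx_0}.
$$
The group $Z$ acts freely on the indices by left translation. The coinvariants under $C$ form a cyclic module, in which rotation sends the indices to $(g^{-1}x_m,x_0,\dots,x_{m-1})$. Let $K(\R)$ be its $(b,B)$ complex and $K^\bullet(\R)$ the complex of its cochains. A tuple of degrees with product in $[g]$ determines the $x_i$ up to translation by $Z$. Therefore $K^\bullet(\R)^Z$ is the complex of cochains on $\R$ supported on $[g]$.

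Define $\rho:K(\A)\to\Omega^\bullet(N^g)$ on the summand indexed by $(x_0,\dots,x_m)$ by
$$
\rho(a_0\otimes\cdots\otimes a_m)=\frac1{m!}\,(x_0)_*\,\Theta_{x_0^{-1}gx_0}(a_0\,da_1\cdots da_m).
$$
This map is $Z$-equivariant. The trace property and the flatness of $\Theta$ give $\rho b=0$ and $\rho B=d\rho$. For a form $\alpha$ on $N^g$ put $\rho^*\alpha=\int_{N^g}\alpha\wedge\rho(\,\cdot\,)$. Below, $C^\bullet(Z,\,\cdot\,)$ denotes group cochains, with differential $\delta$, and total complexes are direct sums.

\begin{lemma}\label{hkr}
The map $\rho^*:\Omega^\bullet(N^g)\to K^\bullet(\A)$ is a quasi-isomorphism, and so are the maps
$$
K^\bullet(\A)^Z\longrightarrow C^\bullet(Z,K^\bullet(\A))\stackrel{\rho^*}{\longleftarrow}C^\bullet(Z,\Omega^\bullet(N^g)).
$$
\end{lemma}

\begin{proof}
First ignore $B$. Before division by $C$, we have the Hochschild complex of the category with objects $x\in\Gamma$ and morphism spaces $\A_{x^{-1}y}$, with coefficients twisted by $g$. Every $\A_\gamma$ contains an invertible element, so all objects are isomorphic. The Morita homotopy therefore retracts the complex continuously onto the chains with $x_0=g^{-1}$ and $x_1=\dots=x_m=e$. These form the Hochschild complex of $C^\infty(N)$ with coefficients in $\A_g$, which is $C^\infty(N)$ with one side twisted by $g$.

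For a diffeomorphism of finite order, the twisted Hochschild--Kostant--Rosenberg theorem \cite{C1,B-N} says that the transpose of $\rho$ identifies the continuous cohomology of this complex with the currents on $N^g$. Since $\rho$ is $C$-invariant, this remains true after division by $C$.

It follows that the transpose of $\rho$ is also a quasi-isomorphism on group cochains, for the differential $b+\delta$. So is the left-hand map, because each $K^m(\A)$ is a product of modules coinduced from the finite group $C$.

Now restore $B$. In the cone of any of these maps, $b+\delta$ is acyclic and raises the total degree, while $B$ lowers it. The top component of a cocycle can thus be removed by a coboundary, and a finite induction shows that the cone is acyclic. Finally, the inclusion of forms into currents is an equivariant quasi-isomorphism.
\end{proof}

The last complex in the lemma computes the cohomology of $EZ\times_ZN^g$ \cite{Bo2}. So an odd cocycle $\phi$ on $\A$ supported on $[g]$ determines a class
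$$
\alpha(\phi)\in\bigoplus_jH^{2j}(EZ\times_ZN^g,\CC),
$$
which vanishes if and only if $\phi$ is a coboundary. We multiply its part of degree $2j$ by $(2\pi i)^{k-j}$ over the components of $N^g$ of dimension $2k-1$. With this normalization $\alpha(\phi^0)=1$.

\subsection{Flat families}

Let $Q$ be a compact manifold, possibly with boundary, and let $\tilde Q\to Q$ be a principal $Z$-covering. Put $\N=\tilde Q\times_ZN$ and $\N^g=\tilde Q\times_ZN^g$.

Let $F(\R)$ be the algebra of matrices $(a_{x,y})_{x,y\in Z}$ with finitely many nonzero entries, such that $a_{x,y}\in\R_{x^{-1}y}$ and $a_{gx,gy}=a_{x,y}$. The group $Z$ acts on it by translating the indices. The formula
$$
\varpi(a^0\otimes\cdots\otimes a^m)=\sum_{x_0,\dots,x_m\in Z}a^0_{x_0,x_1}\otimes\cdots\otimes a^m_{x_m,gx_0}
$$
defines an equivariant chain map $CC(F(\R))\to K(\R)$. Let $(\G(\R),d_Q)$ be the differential graded algebra of $Z$-invariant forms on $\tilde Q$ with values in $F(\R)$, locally with finitely many nonzero entries. Its degree zero part $\G^0(\R)$ has a geometric meaning in two cases.

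An element of $\G^0(\D)$ is a family of operators on the flat Hilbert bundle $\tilde Q\times_Z\ell^2(Z,H)$. It commutes with $C$, which acts by translation on $Z$.

For $\A$, put $\V_z=\bigoplus_{x\in Z}L_{x^{-1}}(z)$. An element $a$ of $F(\A)$ acts on $\V_z$ by the matrix with entries $a_{x,y}(y^{-1}z)$. The finite matrices in $\End\V$ descend to a flat bundle of algebras over $\N$, and $\G^0(\A)$ consists of its $C$-invariant sections. Over $\N^g$ this bundle has the flat trace
$$
\tr_g(a)(z)=\sum_{x\in Z}\Theta_g\big(a_{x,gx}(x^{-1}z)\big).
$$
For an invertible $v\in1+M_q(\G^0(\A))$, define $\ch_g(v)\in H^{\rm odd}(\N^g)$ by \eqref{ch}, using $\tr_g$ and the full differential of $\N$.

Give $CC(\G(\R))$ the differential $d_Q+b+B$. The projection onto $CC(\G^0(\R))$ is a quasi-isomorphism. Indeed, its kernel is complete for the filtration by total form degree, $d_Q$ raises this degree, and the quotients are contractible by $(*)$. So $\Ch(v)$ lifts to a cycle of $CC(\G(\A))$, unique up to a boundary. Multiplying the forms and applying $\varpi$, we obtain a closed invariant form $\Ch_Q(v)$ on $\tilde Q$ with values in $K(\A)$.

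An odd cocycle $\phi$ supported on $[g]$ turns $\Ch_Q(v)$ into a closed even form on $Q$. We multiply its part of degree $2j$ by $(2\pi i)^{-j}$ and denote the resulting class by $\langle\phi,v\rangle$.

\begin{proposition}\label{pairing}
1) With $\alpha(\phi)$ pulled back to $\N^g$,
$$
\langle\phi,v\rangle=\int_{\N^g/Q}\alpha(\phi)\,\ch_g(v).
$$

2) If $A\in1+M_q(\G^0(\D))$ has principal symbol $v$, then $\langle\an,v\rangle$ is the equivariant Chern character at $g$ of the family index $\Ind A\in K_C^0(Q)$.
\end{proposition}

\begin{proof}
We start with a homotopy. Let $(\mathcal H,d)$ be a differential graded algebra, with a graded trace $t$ which takes values in differential forms and commutes with $d$. Given a homomorphism of graded algebras $\theta:\G\to\mathcal H$, put $\partial a=d\theta(a)-\theta(d_Qa)$. Then $\partial$ is a derivation along $\theta$, and $d\partial a=-\partial d_Qa$. Hence
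$$
a^0\otimes\cdots\otimes a^m\longmapsto\frac1{m!}\,t\big(\theta(a^0)\,\partial a^1\cdots\partial a^m\big)
$$
is a chain map from $CC(\G)$ to forms.

Take $\G=\G(\A)$, let $\mathcal H$ be the forms on $\N\times[0,1]$ with values in $\End\V$ which are invariant under $C$, and let $t=\tr_g$. Let $\theta$ multiply forms of degree $j$ on $Q$ by $\mu^j$, where $\mu$ is the coordinate of $[0,1]$. At $\mu=1$, $\partial$ is the differential along $N$, and the lift of $\Ch(v)$ is sent to $\rho\Ch_Q(v)$. At $\mu=0$, the map factors through $\G^0$, and $\partial$ is the full differential. The image is then the form defining $\ch_g(v)$, without the powers of $2\pi i$. These two images are therefore cohomologous.

1) Choose a partition of unity $(\varphi_x)_{x\in Z}$ on $\tilde Q$ made of the translates of one compactly supported function. The formula
$$
\kappa(c)=\sum_{x_0,\dots,x_p}\varphi_{x_0}\,d\varphi_{x_1}\cdots d\varphi_{x_p}\,c(x_0,\dots,x_p)
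$$
is a chain map from homogeneous group cochains to invariant forms on $\tilde Q$. It is natural in the coefficients, and on $C^\bullet(Z,\Omega^\bullet(N^g))$ it induces the pull-back to $\N^g$ \cite{Bo2}. By Lemma \ref{hkr}, $\phi-\rho^*\alpha$ is a coboundary in $C^\bullet(Z,K^\bullet(\A))$, where $\alpha$ represents $\alpha(\phi)$ before normalization. Apply $\kappa$ and pair with $\Ch_Q(v)$. Up to an exact form, this gives
$$
\phi(\Ch_Q(v))=\int_{\N^g/Q}\kappa(\alpha)\wedge\rho\Ch_Q(v).
$$
The homotopy above and the normalizations give 1).

2) The class of $A$ over $\T$ is invertible, and we may replace $\an$ and $v$ by $\psi_g$ and this class. The cocycle $\psi_g=b\tilde\tau_g$ is the image of $\tau_g$ under the connecting map of $0\to\J\to\D\to\T\to0$. The Chern character intertwines the connecting maps of $K$-theory and periodic cyclic homology \cite{Ni}, and the construction of $\Ch_Q$ is natural in the algebra. So we must evaluate $\tau_g$ on the Chern character of the index class $[P]-[P_0]\in K_0(\G^0(\J))$.

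On $F(\J)$ one has $\tau_g\varpi(T)=\sum_x\Tr T_{x,gx}=\Tr(Tg)$. Apply the same homotopy, with this trace and with forms on $Q\times[0,1]$. The result is the class of
$$
\Tr\big((P-P_0)g\big)+\sum_{j\ge1}\frac1{j!}\Big(\frac i{2\pi}\Big)^j\Tr\big(P(d_QP)^{2j}g\big).
$$
This is the Chern--Weil form of $\Ind A$ at $g$.
\end{proof}

\section{The index of a Bott family}

Keep the notation of Section 4, take $Q$ connected, and let $s$ be a section of $\N^g\to Q$. Lift $s$ to a section $z$ of $\mathcal M=\tilde Q\times_ZT_0^*X$. The vertical tangent bundle of $\mathcal M$ along $z$ is a symplectic $C$-bundle $T$ over $Q$. Choose an invariant compatible complex structure on it, and let $E=E_1\oplus E'$ be as in Section 2.2. Let $\omega_i$ be the Chern roots of $E_1$, and let $\omega_j'$ be those of $E'$, with eigenvalues $\lambda_j$. Put
\begin{equation}\label{Ahat}
\hat A_g=\prod_i\frac{\omega_i}{e^{\omega_i/2}-e^{-\omega_i/2}}\ \prod_j\frac{(1-\lambda_j)\,e^{\omega_j'/2}}{1-\lambda_je^{\omega_j'}}\ \in H^{\rm ev}(Q).
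\end{equation}

\begin{proposition}\label{bott}
There is an invertible $v\in1+M_q(\G^0(\A))$, for some $q$, such that:

1) $\int_{\N^g/Q}\alpha\,\ch_g(v)=s^*\alpha\cdot\hat A_g^{-1}$ for every $\alpha\in H^{\rm ev}(\N^g)$;

2) $\langle\topo,v\rangle=1$;

3) $\langle\an,v\rangle=1$.
\end{proposition}

The proof occupies the rest of the section.

\subsection{Construction of the symbol}

The spaces $\bigoplus_{x\in Z}\mathcal S_{x^{-1}z}$ form a bundle $\mathcal E$ over $Q$, on which $C$ acts by translating $x$. Let $\W\subset\mathcal E$ be the sum of the lines of Gaussians for the transported complex structures. Then $\W\otimes\Sym E$ is dense in $\mathcal E$. Locally on $Q$ we have $\mathcal E=\V_z\otimes\mathcal S_z$ and $\W=\V_z\otimes\mathbb V$. So along $s$,
\begin{equation}\label{trW}
\End\V=\End\W,\qquad \tr_g(a)=\frac{\tr_\W(ag)}{\det(1-g|_{E'})}.
\end{equation}
The line $\mathbb V$ is locally a square root of $\det E$, and flat sections of the $L_\gamma$ respect this up to constants. An invariant unitary connection on $E$ thus induces a connection on $\W$. It induces the flat connection of $\End\V$, and its curvature is scalar, with Chern form $\frac12c_1(E)$.

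Locally $\W$ contains the regular representation of $C$. By a partition of unity, we can therefore embed $\Lambda^{\rm ev}E$ equivariantly in $\W^q$ for some $q$, using locally finitely many indices $x$.

Let $c_j,c_j^*$ be the annihilation and creation operators for an orthonormal basis of $E$. Let $\varepsilon_j,\varepsilon_j^*$ be the corresponding exterior products and contractions on $\Lambda E$. The operator
$$
\hat\beta=\sum_j(c_j\otimes\varepsilon_j+c_j^*\otimes\varepsilon_j^*):\ \Sym E\otimes\Lambda^{\rm ev}E\longrightarrow\Sym E\otimes\Lambda^{\rm odd}E
$$
is $U(E)$-equivariant. Both $\hat\beta^*\hat\beta$ and $\hat\beta\hat\beta^*$ equal the total degree. So $\ker\hat\beta$ is spanned by $1\otimes1$, and $\ker\hat\beta^*=0$. The Weyl symbol $\beta(\eta)$ of $\hat\beta$ is linear in $\eta\in T$. It is Clifford multiplication, and represents the Thom class of $T$.

Let $\mathbf r\in T$ be the radial vector at $z$. Choose a $C$-equivariant fibrewise embedding $\nu\mapsto z(\nu)$ of a small ball in $\mathbf r^\perp$ into $\mathcal M$, tangent to the inclusion at $0$. Its image projects onto a tubular neighbourhood $U$ of $s$ in $\N$, and the points of $\mathcal M$ over $U$ are the $e^tz(\nu)$ with $t\in\RR$. Parallel transport extends \eqref{trW} over $U$.

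Let $\chi_1(\nu)$ be a radial cut-off function on the ball, equal to $1$ near $0$. Let $\chi_2(t)$ be nondecreasing, equal to $0$ for $t\le-1$, to $(1+t)/2$ near $0$, and to $1$ for $t\ge1$. Put
$$
\eta(\nu,t)=-\mathbf r+2\chi_1(\nu)\chi_2(t)(\nu+\mathbf r).
$$
This map vanishes only at $z$, where its differential is the identity. Define
$$
a=\beta(-\mathbf r)^{-1}\beta(\eta)\ \text{ on }\Lambda^{\rm ev}E,\qquad a=1\ \text{ on its orthogonal complement in }\W^q.
$$
Then $a$ extends by $1$ to a $C$-invariant symbol of order zero on $\mathcal M$. It equals $1$ near the zero section, and it is invertible except along $z$. Let $v$ be its homogeneous part at infinity.

\subsection{The characteristic classes}

The form defining $\ch_g(v)$ is supported in $U$. By \eqref{trW} and the curvature of $\W$, its class is the ordinary equivariant Chern character of the automorphism $v$, multiplied by
$$
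e^{-c_1(E)/2}\big/\textstyle\prod_j(1-\lambda_j).
$$
Since $a$ is invertible away from $z$, Stokes' theorem reduces the fibre integral of the ordinary character to a small sphere around $z$. There it is the fibre integral of the character of the Thom class. Over $T^g$ this class is the Thom class of $E_1$ times $\sum_p(-1)^p\Lambda^pE'$. The integral is therefore
$$
\pm\prod_i\frac{e^{\omega_i}-1}{\omega_i}\ \prod_j(1-\lambda_je^{\omega_j'}),
$$
with a sign depending only on the rank $k$ of $E_1$. The index formula on $\RR^k$ \cite[Theorem 19.3.1]{H} says that, with our orientation, the integral of \eqref{ch} for $\beta$ over a sphere equals $\ind\hat\beta=1$. So the sign is $+$. The product of the two displayed factors is $\hat A_g^{-1}$. As $U$ retracts onto $s$, this proves 1).

Each $V$ defines a $C$-bundle on $\N$, and $\iota_V$ sends $v$ to the automorphism $v\otimes1$ of $\W^q\otimes V$, extended by the identity. By Proposition \ref{pairing}, $\alpha(\phi^0)=1$ and part 1),
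$$
\langle\topo,v\rangle=\hat A_g^{-1}\cdot s^*\sum_Vc_V\ch_g(V)=\hat A_g^{-1}\cdot s^*\prod p_r(\lambda e^\omega).
$$
The product runs over the eigenvalues $\lambda$ and Chern roots $\omega$ of the complexified vertical tangent bundle of $\N$ along $\N^g$.

The eigenbundles are flat along the horizontal foliation of $\N^g$, which has codimension at most $2n-1$. By Bott's vanishing theorem \cite{Bo1}, their characteristic classes of polynomial degree at least $2n$ vanish. We may thus replace $p_r(\lambda e^\omega)$ by $f_\lambda(\lambda e^\omega)$. Along $s$, the vertical tangent bundle plus a trivial line complexifies to $E\oplus\overline E$. Moreover
$$
f_1(e^\omega)f_1(e^{-\omega})=\frac\omega{e^{\omega/2}-e^{-\omega/2}},\qquad
f_\lambda(\lambda e^\omega)f_{\bar\lambda}(\bar\lambda e^{-\omega})=\frac{(1-\lambda)e^{\omega/2}}{1-\lambda e^\omega}.
$$
So the product pulls back to \eqref{Ahat}, which proves 2).

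\subsection{The family of operators}

Let $\Op_h$ denote semiclassical quantization on $X$. If $a_0$ is a symbol of order zero vanishing near the zero section, then in operator norm
\begin{equation}\label{egorov}
\Phi\Op_h(a_0)=\Op_h(a_0\circ\gamma^{-1})\Phi+O(h),\qquad S\Op_h(a_0)=O(h),
\end{equation}
for $\Phi\in I^0(\gamma)$ and $S\in I^{-1}(\gamma)$. The first relation is Egorov's theorem; see \cite{L-N-T,S-S1}.

Lift a small open subset of $Q$ to $\tilde Q$. Over it, $a-1$ involves a finite set of indices $x$, and its support lies over a ball in $N$. For these $x$ choose $\Phi_x\in I^0(x^{-1})$ whose symbols are unitary, and flat on this ball. They trivialize $\V$ and turn $a$ into a matrix $a'$ of functions. Let $\Phi$ be the diagonal matrix of the $\Phi_x$, and put
$$
A_h'=1+\Phi\Op_h(a'-1)\Phi^*.
$$
By \eqref{egorov}, $A'_h$ changes by $O(h)$ if we change the choices or translate by $C$. Patch these operators by a partition of unity on $Q$ and average over $C$. We obtain $A_h\in1+M_q(\G^0(\D))$, with principal symbol $v$, such that locally $A_h=A_h'+O(h)$.

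\begin{lemma}\label{osc}
For small $h$, the operators $A_h$ are surjective, and their kernels form a trivial line bundle on which $C$ acts trivially.
\end{lemma}

\begin{proof}
Take a sequence $h\to0$, a convergent sequence of points of $Q$, and unit vectors $u_h$ with $\|A_hu_h\|=o(h^{1/2})$. Outside the finite set of indices above, $A'_h$ is the identity, so those components of $u_h$ tend to zero. Put $w_h=\Phi^*u_h$. Since $\Phi^*\Phi-1$ and $\Phi\Phi^*-1$ have order $-1$, \eqref{egorov} gives
$$
\|\Op_h(a')w_h\|=o(h^{1/2}),\qquad u_h=\Phi w_h+o(1).
$$
At a point $z'$ of $T^*X$ we have $a'^*a'\ge c\min(|z'-z|^2,1)$ with $c>0$. Apply the sharp G\aa rding inequality for systems. If $\chi$ is a cut-off function equal to $1$ near $z$, it shows that $(1-\Op_h(\chi))w_h$ and the vectors $\Op_h((z'-z)_j\chi)w_h$ are $O(h^{1/2})$. Thus
$$
w_h=W_h^zf_h+O(h^{1/2}),
$$
where $f_h$, its first derivatives and its products with the coordinates are bounded in $L^2$. A subsequence of $f_h$ converges in $L^2$ to a unit vector $f$.

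Let $f'$ be a Schwartz profile. If it takes values in the orthogonal complement of $\Lambda^{\rm ev}E$, then $\Op_h(a')^*W_h^zf'=W_h^zf'+O(h^{1/2})$. If it takes values in $\Lambda^{\rm ev}E$, then
\begin{equation}\label{taylor}
\Op_h(a')^*W_h^zf'=h^{1/2}\,W_h^z\big(\beta(-\mathbf r)^{-1}\hat\beta\big)^*f'+O(h).
\end{equation}
This follows from Taylor's formula, because the splitting is constant in our flat trivialization. Pairing with $w_h$, we find that $f$ takes values in $\Lambda^{\rm ev}E$ and that $\hat\beta f=0$. So $f$ is a multiple of the $C$-invariant unit section $k$ of $\mathcal E^q$ given by $1\otimes1$. Along the subsequence, $u_h$ is therefore within $o(1)$ of a multiple of $k_h=\Phi W_h^zk$. It follows that $\dim\ker A_h\le1$ for small $h$, uniformly on $Q$.

The same argument for $A_h^*$ would produce a nonzero element of $\ker\hat\beta^*$. Hence $\|A_h^*u\|\ge ch^{1/2}\|u\|$ for small $h$, and $A_h$ has a right inverse of norm $O(h^{-1/2})$.

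The analogue of \eqref{taylor} for $\Op_h(a')$ gives $A_hk_h=O(h)$. So $k_h$ is within $O(h^{1/2})$ of $\ker A_h$, and the kernels form a line bundle. By \eqref{packet}, the local vectors $k_h$ and their translates by $C$ agree up to $O(h^{1/2})$. Patching them, averaging over $C$ and projecting onto the kernel gives a nowhere vanishing invariant section.
\end{proof}

Part 3) of Proposition \ref{bott} now follows from Lemma \ref{osc} and Proposition \ref{pairing}, 2). \qed

\section{Local formula for the index}

\begin{theorem}\label{main}
Let $\Gamma$ be any discrete group acting on $N=S^*X$ by contact diffeomorphisms preserving the coorientation, and let $D\in M_q(\D)$ be elliptic.

1) If $g^r=e$, the cocycles $\an$ and $\topo$ are cohomologous, and
\begin{equation}\label{local}
\ind_gD=\sum_{\gamma\in[g]}\int_{N^\gamma}\ch_\gamma\big(\sigma(D)\otimes\hat A_r\big).
\end{equation}

2) With $r(g)$ the order of $g$,
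\begin{equation}\label{total}
\ind D=\sum_{g\ \text{\rm of finite order}}\ \int_{N^g}\ch_g\big(\sigma(D)\otimes\hat A_{r(g)}\big).
\end{equation}
Only finitely many terms are nonzero.
\end{theorem}

\begin{proof}
Let $\alpha=\alpha(\an-\topo)$. For any $Q$ and $s$ as in Section 5, Propositions \ref{pairing} and \ref{bott} give
$$
0=\langle\an-\topo,v\rangle=s^*\alpha\cdot\hat A_g^{-1},
$$
so $s^*\alpha=0$. Up to homotopy, every map from a compact manifold $Q$ to $EZ\times_ZN^g$ comes from a covering $\tilde Q$ and a smooth section $s$. Every finite complex is homotopy equivalent to a compact manifold with boundary. Hence $\alpha$ vanishes on all homology classes, and $\alpha=0$.

By Lemma \ref{hkr}, $\an-\topo$ is a coboundary. Formula \eqref{local} follows from \eqref{anpair} and \eqref{toppair}, and \eqref{total} then follows from Proposition \ref{loc}. The sum is finite because $\sigma(D)$ and its inverse have finite support in $\Gamma$.
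\end{proof}

In particular, if no element of finite order other than $e$ has a fixed point, then
$$
\ind D=\int_N\ch_e\big(\sigma(D)\otimes\hat A_1\big).
$$
This applies to a single elliptic Fourier integral operator on $X$, with $\Gamma=\mathbb Z$.

For operators between two manifolds we combine Theorem \ref{main} with the theorem of \cite{L-N-T}. Let $X,Y$ be closed and connected, and let $\Phi$ be an almost unitary Fourier integral operator associated with a contact diffeomorphism $\phi:S^*X\to S^*Y$. That theorem states that $\ind\Phi=\int_Me^{\theta_0}\hat A(M)$. Here $M$ is obtained by gluing the two ball bundles by means of $\phi$, and $\theta_0$ is a class of degree two determined by $\Phi$.

\begin{corollary}
Let $D$ be a finite sum of $q\times q$ matrices of Fourier integral operators of order zero, associated with contact diffeomorphisms $\phi_j:S^*X\to S^*Y$ preserving the coorientations. Let $\Gamma$ be the group generated by the $\phi^{-1}\phi_j$. If $\Phi^*D$ is elliptic, then
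$$
\ind D=q\int_Me^{\theta_0}\hat A(M)+\sum_{g\ \text{\rm of finite order}}\ \int_{N^g}\ch_g\big(\sigma(\Phi^*D)\otimes\hat A_{r(g)}\big).
$$
\end{corollary}

\begin{proof}
One has $\ind D=q\ind\Phi+\ind\Phi^*D$.
\end{proof}

\section{Weaker notions of ellipticity}

\subsection{Summable symbols}

For an $\ell^1$-elliptic operator and a general action, the right side of \eqref{local} need not be defined, since the derivatives of the elements of $\Gamma$ may grow exponentially. For isometric actions this difficulty disappears.

\begin{theorem}\label{isom}
Suppose that $\Gamma$ preserves a Riemannian metric on $N$, and let $D$ be $\ell^1$-elliptic. Then \eqref{local} holds, with an absolutely convergent sum. The index of $D$ is the sum of these numbers over the conjugacy classes of elements of finite order, and only finitely many of them are nonzero.
\end{theorem}

\begin{proof}
By Proposition \ref{loc} it suffices to prove \eqref{local}. The closure $G$ of the image of $\Gamma$ in the isometry group is a compact Lie group of contact diffeomorphisms. Cut $G$ into finitely many small Borel sets. Choose operators $\Phi_\gamma\in I^0(\gamma)$ with unitary symbols which, on each set, come from a smooth family defined near its closure. Multiplication by $\Phi_\gamma$ identifies $\A_\gamma$ with $\A_e$ and $\T_\gamma$ with $\T_e$. The products are then equicontinuous, and Borel in the group variables.

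Let $\A^\infty$ and $\T^\infty$ be the algebras of families indexed by $\Gamma$ which are summable for every seminorm. Write $\sigma(D)^{-1}=w\sum_jw_1^j$, with $w,w_1\in M_q(\A)$ and $\|w_1\|_1<1$. By the Leibniz rule and the invariance of the metric, the summed $C^k$ norm of $w_1^j$ is $O(j^k\|w_1\|_1^j)$. So $\sigma(D)$ is invertible over $\A^\infty$, and $D$ is invertible over $\T^\infty$. Quantizing the inverse gives an $R$ as in Proposition \ref{loc}. Hence $\ind_gD=\langle\psi_g,\Ch(D)\rangle$, computed over $\T^\infty$.

Now apply Section 4 to $G$, regarded as a discrete group, and to the image of $g$. Call a cochain on $K(\A)$ or $K(\T)$ \emph{bounded} if it is Borel in the indices $x_i$ and dominated by a seminorm independent of them. The cocycle $\topo$ is bounded. So is $\psi_g$, if $\tilde\tau_g$ is chosen to vanish on the operators $\Op(a)\Phi_\gamma$ which lift $\T$ to $\D$. The homotopies $(*)$ preserve boundedness, so $\an$ and the cochain relating it to $\psi_g$ can be chosen bounded.

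The Morita homotopy of Lemma \ref{hkr}, built from the symbols of the $\Phi_\gamma$, also preserves boundedness. Forgetting the action of the centralizer, we can therefore write
$$
\an-\topo=\rho^*\alpha+(b+B)\psi ,
$$
where $\alpha$ is a closed form on $N^g$ and $\psi$ is bounded. The left side is a coboundary by Theorem \ref{main}. So $\alpha$ is exact by Lemma \ref{hkr}, and we may take $\alpha=0$.

The centralizer in $G$ is compact, and averaging over it makes $\psi$ invariant. Pull the resulting identity back to $\Gamma$ and keep the part supported on $[g]$. Bounded cochains extend continuously to $\A^\infty$ and $\T^\infty$. Pairing with the Chern character gives \eqref{local}.
\end{proof}

\subsection{The maximal crossed product}

Invertibility of the symbol in the maximal $C^*$-crossed product is enough for the Fredholm property \cite{S-S-S}, and one would like the formula to hold in that generality. For a torsion-free group, its only term is $\ind_eD$. This is the $L^2$-index, that is, the von Neumann index of $\sum_\gamma D_\gamma\otimes\lambda(\gamma)$, where $\lambda$ is the regular representation. The standard use of Kazhdan projections shows that no such extension exists, even for isometric actions.

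\begin{theorem}\label{kazhdan}
There are a torsion-free group $\Gamma$ of isometries of $X=S^4\times S^1$ and an operator $D\in M_{32}(\D)$ with the following properties. The symbol of $D$ is invertible over $C(N)\rtimes_{\max}\Gamma$, the $L^2$-index of $D$ is $0$, and $\ind D=-2$.
\end{theorem}

\begin{proof}
Let $\Gamma$ be a dense torsion-free subgroup of $SO(5)$ with property (T), for example a suitable subgroup of finite index in $SO_5(\mathbb Z[1/5])$ \cite{Ma}. It acts on the factor $S^4$.

Form the product of the Euler operator of $S^4$ with a scalar operator of index $-1$ on $S^1$. This gives an $SO(5)$-invariant elliptic operator of order zero from $\Lambda T^*S^4\otimes\CC$ to itself, whose equivariant index is $-2$ times the trivial representation. Extend it by the identity to an operator $D_0$ on the bundle $X\times\Lambda\CC^5$. Let $U$ be the representation of $\Gamma$ on the sections of this bundle.

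Let $\Delta\in\CC\Gamma$ be the average of $(1+\gamma)/2$ over a finite symmetric generating set. By property (T), $\Delta^k$ converges in the maximal group $C^*$-algebra to the projection $p$ onto invariant vectors. Put
$$
D_k=1+U(\Delta^k)(D_0-1).
$$
These operators converge in norm to $1+U(p)(D_0-1)$. Since $\Gamma$ is dense, $U(p)$ is the projection onto the $SO(5)$-invariant sections, so the limit has index $-2$. The symbols converge in the maximal crossed product to $1+p(\sigma(D_0)-1)$, which is invertible because $p$ commutes with $\sigma(D_0)$.

On the other hand, $U\otimes\lambda$ is a multiple of $\lambda$, and $\|\lambda(\Delta)\|<1$. So the operators $\sum_\gamma(D_k)_\gamma\otimes\lambda(\gamma)$ converge in norm to the identity, and are eventually invertible. Take $D=D_k$ with $k$ large.
\end{proof}

\begin{thebibliography}{D-G-M-R}

\bibitem[B-C-M]{B-C-M} A.~J. Berrick, I. Chatterji, G. Mislin, \emph{From acyclic groups to the Bass conjecture for amenable groups}, Math. Ann. 329 (2004), 597--621.

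\bibitem[Bo1]{Bo1} R. Bott, \emph{On a topological obstruction to integrability}, Proc. Sympos. Pure Math. 16 (1970), 127--131.

\bibitem[Bo2]{Bo2} R. Bott, \emph{On some formulas for the characteristic classes of group-actions}, Lecture Notes in Math. 652, Springer, 1978, 25--61.

\bibitem[B-L-T-W]{B-L-T-W} L. Boutet de Monvel, E. Leichtnam, X. Tang, A. Weinstein, \emph{Asymptotic equivariant index of Toeplitz operators and relative index of CR structures}, arXiv:0808.1365.

\bibitem[B-N]{B-N} J.-L. Brylinski, V. Nistor, \emph{Cyclic cohomology of \'etale groupoids}, $K$-Theory 8 (1994), 341--365.

\bibitem[C1]{C1} A. Connes, \emph{Non-commutative differential geometry}, Publ. Math. IH\'ES 62 (1985).

\bibitem[C2]{C2} A. Connes, \emph{Cyclic cohomology and the transverse fundamental class of a foliation}, Geometric methods in operator algebras (Kyoto, 1983), Longman, 1986, 52--144.

\bibitem[C-M]{C-M} A. Connes, H. Moscovici, \emph{Hopf algebras, cyclic cohomology and the transverse index theorem}, Comm. Math. Phys. 198 (1998), 199--246.

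\bibitem[D-G-M-R]{D-G-M-R} R.~J. Deeley, M. Goffeng, A. Masters, E. Rezaei, \emph{A family index theorem for contact degree}, arXiv:2612.15767.

\bibitem[E]{E} C.~L. Epstein, \emph{Subelliptic ${\rm Spin}_\CC$ Dirac operators, III. The Atiyah--Weinstein conjecture}, Ann. of Math. 168 (2008), 299--365.

\bibitem[E-M]{E-M} C.~L. Epstein, R. Melrose, \emph{Contact degree and the index of Fourier integral operators}, Math. Res. Lett. 5 (1998), 363--381.

\bibitem[Go]{Go} T. Goodwillie, \emph{Cyclic homology, derivations, and the free loopspace}, Topology 24 (1985), 187--215.

\bibitem[G-K-N]{G-K-N} A. Gorokhovsky, N. de Kleijn, R. Nest, \emph{Equivariant algebraic index theorem}, arXiv:1701.04041.

\bibitem[G-U-W]{G-U-W} V. Guillemin, A. Uribe, Z. Wang, \emph{Semiclassical states associated with isotropic submanifolds of phase space}, Lett. Math. Phys. 106 (2016), 1695--1728.

\bibitem[H]{H} L. H\"ormander, \emph{The analysis of linear partial differential operators III, IV}, Springer, 1985.

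\bibitem[L-N-T]{L-N-T} E. Leichtnam, R. Nest, B. Tsygan, \emph{Local formula for the index of a Fourier integral operator}, J. Differential Geom. 59 (2001), 269--300.

\bibitem[Ma]{Ma} G.~A. Margulis, \emph{Some remarks on invariant means}, Monatsh. Math. 90 (1980), 233--235.

\bibitem[N-S-S]{N-S-S} V. Nazaikinskii, A. Savin, B. Sternin, \emph{Elliptic theory and noncommutative geometry}, Oper. Theory Adv. Appl. 183, Birkh\"auser, 2008.

\bibitem[Ni]{Ni} V. Nistor, \emph{Higher index theorems and the boundary map in cyclic cohomology}, Doc. Math. 2 (1997), 263--295.

\bibitem[O]{O} OpenAI, \emph{The $\ell^1$-Bass conjecture for discrete groups}, preprint, October 2026, github.com/openai/math.

\bibitem[P]{P} D. Perrot, \emph{Local index theory for certain Fourier integral operators on Lie groupoids}, arXiv:1401.0225.

\bibitem[P-R]{P-R} D. Perrot, R. Rodsphon, \emph{An equivariant index theorem for hypoelliptic operators}, arXiv:1412.5042.

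\bibitem[S-S1]{S-S1} A. Savin, E. Schrohe, \emph{Analytic and algebraic indices of elliptic operators associated with discrete groups of quantized canonical transformations}, arXiv:1812.11550.

\bibitem[S-S2]{S-S2} A. Savin, E. Schrohe, \emph{An index formula for groups of isometric linear canonical transformations}, arXiv:2008.00734.

\bibitem[S-S-S]{S-S-S} A. Savin, E. Schrohe, B. Sternin, \emph{Elliptic operators associated with groups of quantized canonical transformations}, arXiv:1612.02981.

\bibitem[S-St]{S-St} A. Savin, B. Sternin, \emph{Index of elliptic operators for a diffeomorphism}, arXiv:1106.4195.

\bibitem[Si]{Si} B. Simon, \emph{Semiclassical analysis of low lying eigenvalues, I}, Ann. Inst. H. Poincar\'e Sect. A 38 (1983), 295--308.

\bibitem[W]{W} A. Weinstein, \emph{Some questions about the index of quantized contact transformations}, arXiv:math/9808027.

\end{thebibliography}

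\end{document}
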